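\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\tail}{Tail}
\DeclareMathOperator{\dv}{div}
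\DeclareMathOperator{\pv}{p.v.}
\allowdisplaybreaks

\begin{document}

\title[The critical order of the antisymmetric part]{Harnack inequalities for nonsymmetric measurable kernels: the critical order of the antisymmetric part}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{nonlocal operator, nonsymmetry, Harnack inequality, heat kernel, convex integration}
\subjclass[2020]{47G20, 35B65, 35K08, 35R05, 60J76}

\begin{abstract}
We consider nonlocal operators of order $\alpha\in(0,2)$ with bounded measurable coefficients whose kernels have an antisymmetric part of order $\beta$. We prove that Harnack inequalities, H\"older estimates and two-sided heat kernel bounds hold for the operator and its dual, at every ellipticity ratio, if and only if $\beta\le\alpha/2$. For a fixed ratio they persist slightly above $\alpha/2$, although the bilinear form may be unbounded on the energy space. For each $\beta>\alpha/2$ and a large ratio they are destroyed by arbitrarily small antisymmetric parts. The counterexamples come from a convex integration scheme. It also identifies $\alpha/2$ as the sharp H\"older exponent at which distributional solutions to symmetric equations obey the Harnack inequality.
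\end{abstract}

\maketitle

\section{Introduction}

In this article we determine how far from symmetric a measurable jumping kernel may be if solutions to
\begin{align}
\label{PDE}\tag{PDE}
\partial_t u-Lu&=f\quad\text{in } I_R(t_0)\times B_{2R}(x_0),\\
\label{PDEdual}\tag{$\widehat{\text{PDE}}$}
\partial_t u-\hL u&=f\quad\text{in } I_R(t_0)\times B_{2R}(x_0)
\end{align}
are to satisfy the estimates of De Giorgi, Nash and Moser. Here $d\ge1$, $\alpha\in(0,2)$, $I_R(t_0)=(t_0-R^\alpha,t_0+R^\alpha)$, the function $f$ is bounded,
\[
Lu(x)=\pv\int_{\R^d}\big(u(y)-u(x)\big)K(x,y)\d y,
\]
and $\hL$ is the dual of $L$. Let $K_s$ and $K_a$ be the symmetric and the antisymmetric part of $K$. Both equations are understood through the form $\cE=\cE^{K_s}+\cE^{K_a}$, where
\begin{align*}
\cE^{K_s}(u,v)&=\frac12\iint\big(u(x)-u(y)\big)\big(v(x)-v(y)\big)K_s(x,y)\d y\d x,\\
\cE^{K_a}(u,v)&=\iint\big(u(x)-u(y)\big)v(x)K_a(x,y)\d y\d x.
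\end{align*}
For $\Lambda\ge1$, $\beta\in(0,\alpha)$ and $A>0$, let $\cK(\Lambda,\beta,A)$ be the class of measurable kernels with
\begin{gather}
\label{Kell}\tag{$K_\asymp$}
|x-y|^{-d-\alpha}\le K(x,y)\le\Lambda|x-y|^{-d-\alpha},\\
\label{Kbeta}\tag{$K_\beta$}
|K_a(x,y)|\le A|x-y|^{-d-\beta}.
\end{gather}
The model case is
\begin{equation}\label{eq:model}
K(x,y)=\big(a(x,y)+V(x)-V(y)\big)|x-y|^{-d-\alpha},
\end{equation}
with a symmetric measurable coefficient $a$ and $V\in C^{\alpha-\beta}(\R^d)$.

There are two natural candidates for the critical value of $\beta$. If $\beta<\alpha\wedge1$, the antisymmetric part acts on smooth functions and disappears under blow-up, so scaling suggests $\alpha\wedge1$. Energy methods, on the other hand, need $K_a^2/K_s$ to be integrable, which in our class means $\beta<\alpha/2$. This is the range in which Kassmann and Weidner \cite{KW1,KW2} established H\"older and Harnack estimates. We show that the energy condition is not necessary, but that its exponent $\alpha/2$ is the true threshold as soon as all ellipticity ratios are allowed.

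\subsection{Main results}

For $0<\nu<1$ put $\omega(\nu)=\int_{\R^d}(1-\cos h_1)|h|^{-d-2\nu}\d h$. We call $\sigma\in(\frac\alpha2,\alpha\wedge1)$ \emph{admissible} for $\Lambda$ if
\begin{equation}\label{eq:adm}
\frac{\Lambda-1}{\Lambda+1}\,\sqrt{\omega(\sigma)\,\omega(\alpha-\sigma)}<\omega(\alpha/2).
\end{equation}
Since $\log\omega$ is smooth, $\sigma=\frac\alpha2+c\Lambda^{-1/2}$ is admissible for some $c=c(d,\alpha)>0$. Every $\sigma\in(\frac\alpha2,\alpha\wedge1)$ is admissible if $\Lambda$ is close enough to $1$. Weak solutions to \eqref{PDE} are taken in $H^\sigma_{loc}$ and weak solutions to \eqref{PDEdual} in $H^{\alpha-\sigma}_{loc}$. For $\beta<\alpha/2$ both classes contain the solutions of finite energy, see Section~\ref{sec:weak}. We write
\[
\rho_t(x)=\frac{t}{(t^{1/\alpha}+|x|)^{d+\alpha}},\qquad
\tail(u;x_0,R)=\int_{\R^d}|u(y)|\,\rho_{R^\alpha}(y-x_0)\d y,
\]
and $Q^\ominus=(t_0-\frac12R^\alpha,t_0)\times B_R(x_0)$, $Q^\oplus=(t_0+\frac12R^\alpha,t_0+R^\alpha)\times B_R(x_0)$.

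The first result carries the regularity theory up to and beyond $\beta=\alpha/2$.

\begin{theorem}\label{thm:pos}
Let $\sigma$ be admissible for $\Lambda$, let $0<\beta<\sigma$ and $K\in\cK(\Lambda,\beta,A)$. There are $C,\gamma_0>0$, depending only on $d,\alpha,\Lambda,\sigma,\beta,A$, such that every weak solution $u$ to \eqref{PDE} or to \eqref{PDEdual} with $0<R\le1$ has the following properties.
\begin{itemize}
\item[(i)] It is locally bounded, and
\[
\sup_{Q^\ominus}|u|\le CR^{-\alpha}\int_{t_0-R^\alpha}^{t_0}\tail(u(t);x_0,R)\d t+CR^\alpha\|f\|_\infty .
\]
\item[(ii)] If $u\ge0$ in $I_R(t_0)\times\R^d$, then
\begin{equation}\label{eq:PHI}
\sup_{Q^\ominus}u\le C\inf_{Q^\oplus}u+CR^\alpha\|f\|_\infty .
\end{equation}
\item[(iii)] If $u$ is bounded in $I_R(t_0)\times\R^d$, then for a.e.\ $(t,x),(t',x')\in I_{R/2}(t_0)\times B_R(x_0)$
\begin{equation}\label{eq:Hoelder}
|u(t,x)-u(t',x')|\le C\big(\|u\|_\infty+R^\alpha\|f\|_\infty\big)\Big(\frac{|x-x'|+|t-t'|^{1/\alpha}}{R}\Big)^{\gamma_0}.
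\end{equation}
\end{itemize}
Moreover, $L$ with domain $H^\sigma(\R^d)$ generates an analytic semigroup on $H^{\sigma-\alpha}(\R^d)$. Its kernel $q$ satisfies
\begin{equation}\label{eq:HK}
C^{-1}\rho_t(x-y)\le q_t(x,y)\le C\rho_t(x-y)\qquad\text{for }0<t\le1\text{ and a.e. }x,y.
\end{equation}
\end{theorem}

The second result shows that no exponent above $\alpha/2$ works for all $\Lambda$, however small $A$ is. By ``periodic'' we mean $2\pi$-periodic in each variable, and $\T^d$ is the corresponding torus.

\begin{theorem}\label{thm:neg}
Let $\frac\alpha2<\beta<\alpha$. There is $\Lambda\le\exp\big(C(d,\alpha)/(\beta-\frac\alpha2)\big)$ such that, for every $\eps\in(0,1)$, each of the following statements is true for some $K\in\cK(\Lambda,\beta,\eps)$ with bounded $K_a$.
\begin{itemize}
\item[(i)] The equation $\hL u=0$ has a smooth periodic solution $0<u\le3$ such that $\inf_Bu\le\eps$ and $\fint_Bu\ge\frac15$ for every ball $B$ of radius at least $\eps$.
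\item[(ii)] The equation $\hL u=0$ has a smooth periodic solution $u>0$ with $\|u\|_{L^2(\T^d)}\le\eps\,u(0)$.
\end{itemize}
If $\alpha\ge1$, the same holds for the following statements.
\begin{itemize}
\item[(iii)] Given in advance a continuous periodic function $\phi\ge0$, the equation $\hL u=0$ has a smooth periodic solution $u>0$ with $\|u-\phi\|_\infty\le\eps$.
\item[(iv)] The equation $\partial_tu=Lu$ in $\R\times B_1$ has a solution of finite energy with $0\le u\le1$, $u=1$ for $t<0$, and $\|u\|_{L^2((0,\infty)\times B_1)}\le\eps$. Furthermore, if $d\ge2$ and $0\le\phi\in C^2_b(\R^d)$ does not depend on $x_1$, then $Lu=0$ in $B_1$ has a solution $u\ge0$ of finite energy with $u=\phi$ outside $B_1$ and $\|u-\phi\|_{L^2(B_1)}\le\eps\|\phi\|_{C^2}$.
\end{itemize}
\end{theorem}

By (i) and (ii), the weak Harnack inequality, the H\"older estimate and the local boundedness estimate all fail for $\hL$. By (iv), if $\alpha\ge1$, the parabolic Harnack inequality fails for $L$, and for $d\ge2$ so does the elliptic one. The two theorems combine as follows.

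\begin{corollary}\label{cor:iff}
Let $0<\beta<\alpha$. Say that an estimate holds \emph{at order $\beta$} if, for all $\Lambda$ and $A$, it holds with uniform constants for all $K\in\cK(\Lambda,\beta,A)$ with bounded $K_a$ and all solutions of finite energy. Each of the following holds at order $\beta$ if and only if $\beta\le\alpha/2$:
\begin{itemize}
\item[(a)] the Harnack inequality \eqref{eq:PHI} for $\hL$;
\item[(b)] the H\"older estimate \eqref{eq:Hoelder} for $\hL$;
\item[(c)] the heat kernel bounds \eqref{eq:HK};
\item[(d)] in case $\alpha\ge1$, the Harnack inequality \eqref{eq:PHI} for $L$.
\end{itemize}
\end{corollary}

The restriction in (d) is natural. For $\alpha<1$ the operator $L$ can be treated in nondivergence form, and its harmonic functions satisfy a Harnack inequality without any condition on $K_a$, see \cite{BaLe02,SoVo04}.

The cause of Theorem~\ref{thm:neg} is a property of \emph{symmetric} equations.

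\begin{theorem}\label{thm:sym}
Let $(\alpha-1)_+<\gamma<\frac\alpha2$. There is $\Lambda$ such that each of the following statements is true for some symmetric kernel satisfying \eqref{Kell}.
\begin{itemize}
\item[(i)] There is a nonconstant periodic $u\in C^\gamma(\R^d)$ with $\cE(u,\varphi)=0$ for all $\varphi\in C_c^\infty(\R^d)$, the integral being absolutely convergent. If $\alpha\ge1$, then $u$ can be chosen uniformly as close as we wish to any continuous periodic function given in advance.
\item[(ii)] For some smooth periodic $f$, the equation $-Lv=f$ has a periodic solution $v\in H^{\alpha/2}_{loc}(\R^d)$ that does not belong to $W^{\alpha-\gamma,1}_{loc}(\R^d)$.
\end{itemize}
\end{theorem}

In (i), the function $u-\min u$ is a nontrivial nonnegative solution with a zero. In contrast, distributional solutions of class $C^{\alpha/2}$ lie in $H^{\alpha-\sigma}_{loc}$, so Theorem~\ref{thm:pos} applies to them. Thus $\alpha/2$ plays for these linear equations the role that $1/3$ plays in Onsager's conjecture \cite{Ise18}.

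\begin{remark}
(i) For $\beta\ge\alpha/2$ the form $\cE$ need not be bounded on $H^{\alpha/2}\times H^{\alpha/2}$. In \eqref{eq:model}, let $u\in C_c^\infty(B_1)$ and let $\zeta$ be a cutoff function equal to $1$ on $B_2$. Then $\cE^{K_a}(u,\zeta)=c\langle(-\Delta)^{\alpha/2}V,u\rangle+O(\|u\|_{L^1})$, which is unbounded unless $V\in H^{\alpha/2}_{loc}(B_1)$. Hence Theorem~\ref{thm:pos} reaches outside the theory of sectorial forms on the energy space.

(ii) For fixed large $\Lambda$, the critical order lies between $\frac\alpha2+c\Lambda^{-1/2}$ and $\frac\alpha2+C/\log\Lambda$. We do not determine its exact value. Note also that \cite{KW1,KW2} admit symmetric parts that are more general than \eqref{Kell}.
\end{remark}

\subsection{Related literature}

Square integrability conditions on $K_a$ go back to the construction of semi-Dirichlet forms in \cite{FuUe12,ScWa15} and to the study of the Dirichlet problem in \cite{FKV15}. The closest works are \cite{KW1}, on the weak Harnack inequality and H\"older estimates, and \cite{KW2}, on local boundedness, the elliptic Harnack inequality and a parabolic one with a tail term. For symmetric kernels, \eqref{eq:PHI} and \eqref{eq:HK} are due to Chen and Kumagai \cite{ChKu03}, and \cite{KW3} gives an analytic proof of \eqref{eq:PHI}.

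Larger antisymmetric parts have been treated under additional structure. Imbert and Silvestre \cite{ImSi20} impose cancellation conditions on $K_a$. Heat kernel bounds are known for H\"older continuous coefficients \cite{ChZh16,Jin17} and for lower order perturbations of the fractional Laplacian \cite{BoJa07,ChWa18}. In these perturbation results scaling predicts the correct range. Theorem~\ref{thm:neg} shows that it no longer does when the leading coefficient is only measurable. The recent counterexamples to $L^p$ estimates in \cite{DJK26,JiXu26} concern a different class, namely operators in nondivergence form.

Kuusi, Mingione and Sire \cite{KMS15} discovered that solutions to symmetric equations have slightly more than $\alpha/2$ derivatives, see also \cite{Sch16,ABES19}. This gain is the source of Theorem~\ref{thm:pos}. We reprove it in the form we need, combining the perturbation argument of Meyers \cite{Mey63} with the unbalanced Cauchy--Schwarz inequality used in \cite{ABES19}. We then insert it into a perturbation series of the kind used in \cite{BoJa07}. Examples of limited regularity modeled on Meyers' example are given in \cite{BDKL25}. By Theorem~\ref{thm:sym}(ii), the gain tends to zero as $\Lambda\to\infty$ even when it is measured in $L^1$, and even for $d=1$.

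For second order equations, pathological solutions below the energy space were found by Serrin \cite{Ser64} and were constructed by convex integration in \cite{AFS08}. Our construction follows the principle of Nash \cite{Nas54} and of De Lellis and Sz\'ekelyhidi \cite{DLS13}: an error is cancelled by the mean value of a product of two fast oscillations. Here one oscillation is placed in the solution and the other in the kernel. The length of the jumps is an additional free parameter, and its choice produces the exponent $\alpha/2$.

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and the solution concept. Heat kernel bounds are proved in Section~\ref{sec:HK}, and Section~\ref{sec:Harnack} completes the proof of Theorem~\ref{thm:pos}. Section~\ref{sec:CI} contains the convex integration scheme. The remaining results are deduced from it in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

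In Sections~\ref{sec:prelim}--\ref{sec:Harnack}, $\sigma$ is admissible for $\Lambda$, $0<\beta<\sigma$ and $K\in\cK(\Lambda,\beta,A)$. Unless stated otherwise, constants $c,C>0$ depend only on $d,\alpha,\Lambda,\sigma,\beta$. Suprema and infima are essential ones, and $H^\nu=H^\nu(\R^d)$.

\subsection{Tail terms and scaling}
We set $w=\rho_1$ and $\|u\|_w=\int|u|w=\tail(u;0,1)$, and we denote the corresponding space by $L^1_w$. Since $\rho_t$ is comparable to the density of the isotropic $\alpha$-stable process,
\begin{equation}\label{eq:CK}
\rho_t*\rho_\tau\asymp\rho_{t+\tau}.
\end{equation}
Also, $\rho_\tau(y)\asymp\rho_t(x)$ whenever $\tau\asymp t$ and $|x-y|\le Ct^{1/\alpha}$.

If $u$ solves one of our equations, then $u(t_0+r^\alpha t,x_0+rx)$ solves it with $f$ rescaled and multiplied by $r^\alpha$, and with the kernel
\begin{equation}\label{eq:scaling}
r^{d+\alpha}K(x_0+rx,x_0+ry)\in\cK(\Lambda,\beta,Ar^{\alpha-\beta}).
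\end{equation}
We use one result from the symmetric theory.

\begin{theorem}[\cite{ChKu03}]\label{thm:ChKu}
For a symmetric kernel comparable to $|x-y|^{-d-\alpha}$, the semigroup of the form $(\cE,H^{\alpha/2})$ has a continuous kernel $p$ with $\int p_t(x,y)\d y=1$ and $p_t(x,y)\asymp\rho_t(x-y)$ for $0<t\le1$. The constants depend only on $d$, $\alpha$ and the comparability constants.
\end{theorem}

\subsection{Weak solution concept}\label{sec:weak}
We treat both equations at once and let
\[
(\cL,\nu)=(L,\sigma)\qquad\text{or}\qquad(\cL,\nu)=(\hL,\alpha-\sigma).
\]
In both cases $\nu$ and $\alpha-\nu$ lie in $(0,1)$. We put $\langle Lu,\varphi\rangle=-\cE(u,\varphi)$ and $\langle\hL u,\varphi\rangle=-\cE(\varphi,u)$. The operators belonging to $K_s$ and $K_a$ are denoted by $L_s$ and $L_a$. Recall that
\begin{equation}\label{eq:Gagliardo}
[u]_\nu^2:=\iint\frac{|u(x)-u(y)|^2}{|x-y|^{d+2\nu}}\d y\d x=2\omega(\nu)\big\||\xi|^\nu\hat u\big\|_{L^2}^2 .
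\end{equation}
The inequalities of Cauchy--Schwarz and Minkowski give
\begin{equation}\label{eq:bounded}
|\cE^{K_s}(u,v)|\le\tfrac\Lambda2[u]_\nu[v]_{\alpha-\nu},\qquad
\|L_au\|_{L^2}\le A\int\frac{\|u(\cdot+h)-u\|_{L^2}}{|h|^{d+\beta}}\d h\le CA\|u\|_{H^\sigma}.
\end{equation}
Hence $\cL\colon H^\nu\to H^{\nu-\alpha}$ is bounded, and $\cL-L_s$ has norm at most $CA$. In the same way, $\cL u$ is a distribution on an open set $\Omega$ if $u\in H^\nu_{loc}(\Omega)\cap L^1_w$.

\begin{definition}
A \emph{weak solution} to $\partial_tu-\cL u=f$ in $I\times\Omega$ is a function $u\in L^1_{loc}(I;H^\nu_{loc}(\Omega)\cap L^1_w)$ that satisfies the equation in the sense of distributions. It is \emph{smooth in time} if $u\in C^\infty(I;H^\nu_{loc}(\Omega)\cap L^1_w)$.
\end{definition}

If \eqref{Kbeta} holds with some exponent below $\alpha/2$, for instance if $K_a$ is bounded, one can also consider distributional solutions in $L^2_{loc}(I;H^{\alpha/2}_{loc}(\Omega)\cap L^1_w)$. We call them \emph{solutions of finite energy}. They are weak solutions for every admissible $\sigma$. For $\hL$ this is clear. For $L$ it follows from Lemma~\ref{lem:higher} below, because $L_au\in L^2_{loc}$.

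\section{Heat kernel estimates}\label{sec:HK}

Fix $\kappa\in(0,\frac12)$ so small that \eqref{eq:adm} remains true with $\frac{\Lambda-1+\kappa}{\Lambda+1-\kappa}$ in place of $\frac{\Lambda-1}{\Lambda+1}$.

\subsection{Higher differentiability}
In this subsection the lower bound in \eqref{Kell} may be weakened to $(1-\kappa)|x-y|^{-d-\alpha}$.

\begin{lemma}\label{lem:resolvent}
There is $\delta_0>0$ such that, if $A\le\delta_0$ and $\operatorname{Re}z\ge1$, the operator $z-\cL\colon H^\nu\to H^{\nu-\alpha}$ is invertible and
\begin{equation}\label{eq:resolvent}
|z|\,\|u\|_{H^{\nu-\alpha}}+\|u\|_{H^\nu}\le C\|(z-\cL)u\|_{H^{\nu-\alpha}} .
\end{equation}
The same is true for $L_s$ and both values of $\nu$, without any condition on $A$.
\end{lemma}

\begin{proof}
By \eqref{eq:bounded} it is enough to consider $L_s$. Write $L_s=-\mu(-\Delta)^{\alpha/2}+B$ with $\mu=\frac12(\Lambda+1-\kappa)\omega(\alpha/2)$. The kernel of $B$ is symmetric and bounded in modulus by $\frac12(\Lambda-1+\kappa)|x-y|^{-d-\alpha}$. By Cauchy--Schwarz, \eqref{eq:Gagliardo} and the choice of $\kappa$, there is $\theta<1$ with
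\[
|\langle Bu,v\rangle|\le\theta\mu\big\||\xi|^\nu\hat u\big\|_{L^2}\big\||\xi|^{\alpha-\nu}\hat v\big\|_{L^2},
\quad\text{hence}\quad
\big\||\xi|^{\nu-\alpha}\widehat{Bu}\big\|_{L^2}\le\theta\mu\big\||\xi|^\nu\hat u\big\|_{L^2}.
\]
If $u\in H^\nu$ and $(z-L_s)u=g$, then $\hat u=(\hat g+\widehat{Bu})/(z+\mu|\xi|^\alpha)$. Therefore
\[
\big\||\xi|^\nu\hat u\big\|_{L^2}\le C\|g\|_{H^{\nu-\alpha}}+\theta\big\||\xi|^\nu\hat u\big\|_{L^2}.
\]
It follows that $\|Bu\|_{H^{\nu-\alpha}}\le C\|g\|_{H^{\nu-\alpha}}$, and the formula for $\hat u$ gives \eqref{eq:resolvent}. The same estimate holds with $tB$, $0\le t\le1$, in place of $B$. The method of continuity yields invertibility.
\end{proof}

Consequently, for $A\le\delta_0$, the operator $\cL$ with domain $H^\nu$ generates an analytic semigroup on $H^{\nu-\alpha}$. By interpolation between $H^{\nu-\alpha}$ and $H^\nu$, this semigroup is strongly continuous on $L^2$, and
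\begin{equation}\label{eq:smoothing}
\|e^{t\cL}\|_{L^2\to L^2}\le C,\qquad\|e^{t\cL}\|_{L^2\to H^\nu}\le Ct^{-\nu/\alpha}\qquad(0<t\le1).
\end{equation}
On $L^2$, the semigroups $e^{tL}$ and $e^{t\hL}$ are adjoint to each other because their resolvents are. Since $H^\sigma\subset H^{\alpha/2}$, the semigroup $e^{tL_s}$ is the one from Theorem~\ref{thm:ChKu}.

\begin{lemma}\label{lem:higher}
Let $I=(-2,2)$ and $\partial_tv-L_sv=g$ in $I\times B_3$. Then
\[
\|v\|_{L^2((-1,1);H^\sigma(B_2))}\le C\big(\|v\|_{L^2(I;H^{\alpha/2}(B_3))}+\|v\|_{L^2(I;L^1_w)}+\|g\|_{L^2(I\times B_3)}\big)
\]
whenever the right-hand side is finite.
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(I\times B_3)$ be equal to $1$ on $(-1,1)\times B_2$. At each time,
\begin{equation}\label{eq:commutator}
\cE^{K_s}(\zeta v,\varphi)-\cE^{K_s}(v,\zeta\varphi)=\frac12\iint\big(\zeta(x)-\zeta(y)\big)\big(v(y)\varphi(x)-v(x)\varphi(y)\big)K_s(x,y)\d y\d x .
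\end{equation}
On $B_3\times B_3$ we write the second factor as $(v(y)-v(x))\varphi(x)+v(x)(\varphi(x)-\varphi(y))$. Since $\zeta$ is Lipschitz and $\sigma<1$, Cauchy--Schwarz bounds this part of the integral by
\[
C\|v\|_{H^{\alpha/2}(B_3)}\|\varphi\|_{L^2}+C\|v\|_{L^2(B_3)}[\varphi]_{\alpha-\sigma}.
\]
The rest is at most $C\|v\|_w\|\varphi\|_{L^2}$. Hence the norm of $(\partial_t+1-L_s)(\zeta v)$ in $L^2(\R;H^{\sigma-\alpha})$ is bounded by the right-hand side of the claim. Now take the Fourier transform in time. The operator $1+i\tau-L_s$ is injective on $H^{\alpha/2}$ for real $\tau$. So Lemma~\ref{lem:resolvent} and Plancherel's theorem give the required bound for $\zeta v$ in $L^2(\R;H^\sigma)$.
\end{proof}

\subsection{The perturbation series}
We split off a bounded part of the kernel. Let
\[
K^\flat(x,y)=\begin{cases}K(x,y)-\kappa,&|x-y|\le1,\\(1-\kappa)|x-y|^{-d-\alpha},&|x-y|>1,\end{cases}
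\qquad J=K-K^\flat .
\]
The previous subsection applies to $K^\flat$. Moreover, $K^\flat_a=K_a\ind_{\{|x-y|\le1\}}$ and $J(x,y)\asymp w(x-y)$. We have
\begin{equation}\label{eq:split}
\cL=\cL^\flat+\cJ-W,\qquad W(x)=\int J(x,y)\d y,
\end{equation}
where $\cJ$ is the integral operator with kernel $J(x,y)$ if $\cL=L$, and with kernel $J(y,x)$ if $\cL=\hL$. Let $P_t$ and $p_t$ be the semigroup and the heat kernel of $K^\flat_s$, and put
\[
D_r(\tau,z,y)=\int_{|h|\le r}\frac{|p_\tau(z+h,y)-p_\tau(z,y)|}{|h|^{d+\beta}}\d h .
\]
We have no pointwise bound for $D_1$, because the H\"older exponent of $p$ may be smaller than $\beta$. The following averaged bound is enough.

\begin{lemma}\label{lem:key}
For $0<t\le1$ and $x,y\in\R^d$,
\[
\int_0^t\int_{\R^d}\rho_{t-\tau}(x-z)D_1(\tau,z,y)\d z\d\tau\le C\rho_t(x-y).
\]
\end{lemma}

\begin{proof}
Decompose $(0,t)$ into intervals $I_j$ with midpoints $\tau_j$ and lengths $2r_j^\alpha$ such that $4r_j^\alpha\le\tau_j\wedge(t-\tau_j)\le8r_j^\alpha$. For this, bisect the intervals $[2^{-i-1}t,2^{-i}t]$, $i\ge1$, and their mirror images. Note that $\sum_jr_j^{\alpha-\beta}\le C$.

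Step 1: We claim that for every $j$ and every $z_0\in\R^d$
\begin{equation}\label{eq:Morrey}
\int_{I_j}\fint_{B_{r_j}(z_0)}D_{r_j}(\tau,z,y)\d z\d\tau\le Cr_j^{\alpha-\beta}M,\qquad M:=\rho_{\tau_j}(z_0-y).
\end{equation}
The function $v(\tau,z)=p_{\tau_j+r_j^\alpha\tau}(z_0+r_jz,y)$ solves the rescaled symmetric equation in $(-3,3)\times\R^d$. By Theorem~\ref{thm:ChKu} and \eqref{eq:CK}, we have $0\le v(\tau)\le CM$ on $B_5$ and $\|v(\tau)\|_w\le CM$ for $|\tau|<3$. Let $\zeta\in C_c^\infty((-3,3)\times B_4)$ be equal to $1$ on $(-2,2)\times B_3$. We test the equation with $\zeta^2v$ and use \eqref{eq:commutator} with $\varphi=\zeta v$:
\[
c\int[\zeta v]_{\alpha/2}^2\d\tau\le\iint v^2|\zeta\partial_\tau\zeta|\d z\d\tau+\iiint\frac{(\zeta(z)-\zeta(z'))^2}{|z-z'|^{d+\alpha}}v(z)v(z')\d z\d z'\d\tau\le CM^2 .
\]
Lemma~\ref{lem:higher} now gives $\|v\|_{L^2((-1,1);H^\sigma(B_2))}\le CM$. Since $\beta<\sigma$, Cauchy--Schwarz yields
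\[
\int_{-1}^1\int_{B_1}\int_{|h|\le1}\frac{|v(\tau,z+h)-v(\tau,z)|}{|h|^{d+\beta}}\d h\d z\d\tau\le CM,
\]
which is \eqref{eq:Morrey} after scaling back.

Step 2: On $I_j\times B_{r_j}(z_0)$ we have $\rho_{t-\tau}(x-z)\le C\rho_{t-\tau_j}(x-z_0)$. We multiply \eqref{eq:Morrey} by the latter quantity and integrate in $z_0$. By \eqref{eq:CK},
\[
\int_{I_j}\int\rho_{t-\tau}(x-z)D_{r_j}(\tau,z,y)\d z\d\tau\le Cr_j^{\alpha-\beta}\rho_t(x-y).
\]

Step 3: Let $n_j(h)=|h|^{-d-\beta}\ind_{\{r_j<|h|\le1\}}$. Then $\|n_j\|_{L^1}\le Cr_j^{-\beta}$, and $n_j(h)\le Ct^{-1}\rho_t(h)$ for $|h|\ge t^{1/\alpha}$. Hence $n_j*\rho_t\le C(r_j^{-\beta}+t^{-1})\rho_t$. Since $(D_1-D_{r_j})(\tau,z,y)\le C(n_j*\rho_\tau+r_j^{-\beta}\rho_\tau)(z-y)$, we obtain
\[
\int_{I_j}\int\rho_{t-\tau}(x-z)(D_1-D_{r_j})(\tau,z,y)\d z\d\tau\le C\big(r_j^{\alpha-\beta}+t^{-1}|I_j|\big)\rho_t(x-y).
\]
It remains to sum the estimates of Steps 2 and 3 over $j$.
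\end{proof}

\begin{proposition}\label{prop:HK}
Let $A\le\delta_0$, with $\delta_0$ small enough. For $0<t\le1$, the operators $e^{tL^\flat}$ and $e^{tL}$ have kernels $q^\flat_t$ and $q_t$, and almost everywhere
\begin{equation}\label{eq:qflat}
|q_t^\flat(x,y)-p_t(x,y)|\le CA\rho_t(x-y),\qquad q^\flat_t(x,y)\asymp q_t(x,y)\asymp\rho_t(x-y).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:bounded} and \eqref{eq:smoothing}, $\|L^\flat_aP_\tau\|_{L^2\to L^2}\le CA\tau^{-\sigma/\alpha}$. As $\sigma<\alpha$, Duhamel's formula
\[
e^{tL^\flat}=P_t+\int_0^te^{(t-\tau)L^\flat}L_a^\flat P_\tau\d\tau
\]
extends from $H^\sigma$ to $L^2$. For small $A$ it can be iterated. This gives the norm convergent series $e^{tL^\flat}=\sum_{n\ge0}P^{(n)}_t$, where $P^{(0)}_t=P_t$ and $P_t^{(n+1)}=\int_0^tP^{(n)}_{t-\tau}L^\flat_aP_\tau\d\tau$. We have
\[
|L^\flat_aP_\tau g(z)|\le A\int D_1(\tau,z,y)|g(y)|\d y .
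\]
By Lemma~\ref{lem:key}, Fubini's theorem and induction, $P^{(n)}_t$ has a kernel bounded in modulus by $C(CA)^n\rho_t(x-y)$. Together with Theorem~\ref{thm:ChKu}, this proves the claims on $q^\flat$.

Let $\overline W=\sup W\le C$. By \eqref{eq:split}, $L+\overline W$ is the sum of $L^\flat$ and a positive operator that is dominated by $g\mapsto C(g+w*g)$. All terms in the corresponding series for $e^{t(L+\overline W)}$ are nonnegative, and the first one has the kernel $q^\flat_t$. By \eqref{eq:CK}, the term of order $n\ge1$ has a kernel bounded by $\frac{(Ct)^n}{n!}(\rho_t+w)(x-y)$. Since $tw\le\rho_t$, the claim on $q$ follows.
\end{proof}

For general $A$ we apply this to the kernel \eqref{eq:scaling} with $Ar^{\alpha-\beta}=\delta_0$. We find that $\cL$ generates an analytic semigroup, with two-sided kernel bounds for $t\le r^\alpha$. The semigroup property and \eqref{eq:CK} extend the bounds to any bounded time interval, with constants that also depend on $A$ and on the interval. This proves the last assertion of Theorem~\ref{thm:pos}.

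\section{Harnack inequalities}\label{sec:Harnack}

Powers and truncations of the solution are of no use as test functions here, since the energy does not control $\cE^{K_a}$. We test instead with the positive part of a solution to the adjoint equation and use Kato's inequality in its semigroup form.

\subsection{A weak Harnack inequality}

\begin{proposition}\label{prop:WH}
There are $R_*\ge8$ with $R_*^\alpha\ge2$ and $\delta_1,c,C>0$ with the following property. Let $Ar^{\alpha-\beta}\le\delta_1$, $0<T\le r^\alpha$ and $k\in\R$. Let $u$ be a weak solution to $\partial_tu-\cL u=f$, smooth in time, in an open cylinder containing $[t_1-T,t_1]\times B_{R_*r}(x_1)$, and let $u\ge k$ on the latter set. Then
\begin{align*}
\inf_{B_r(x_1)}u(t_1)-k\ge{}&r^{-\alpha}\int_{t_1-T}^{t_1}\Big(c\tail\big((u(t)-k)_+;x_1,r\big)-C\tail\big((u(t)-k)_-;x_1,r\big)\Big)\d t\\
&-C\big(r^\alpha\|f\|_\infty+Ar^{\alpha-\beta}|k|\big).
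\end{align*}
\end{proposition}

\begin{proof}
By scaling we assume $r=1$, $x_1=0$, $t_1=T$ and $A\le\delta_1\le\delta_0$. Let $S_t=e^{t\cL^\flat}$. Its adjoint $S^*_t$ is the semigroup of the dual operator, whose domain is $H^{\alpha-\nu}$. Both have kernels comparable to $\rho_t$.

Step 1: The test function. Let $0\le\phi\in C_c^\infty(B_1)$ with $\int\phi=1$, and put
\[
\Phi(\tau)=S^*_\tau\big(\phi-\Gamma w\ind_{\{|x|>R_*/4\}}\big),\qquad0\le\tau\le1 .
\]
For $|x|\ge R_*/2$, \eqref{eq:qflat} gives $\Phi(\tau,x)\le(C-c\Gamma)w(x)$, with constants independent of $R_*\ge8$. We fix $\Gamma$ such that this is negative. Next, $\int\Phi(\tau)\ge c-C\Gamma R_*^{-\alpha}$. Fixing $R_*$ large, we obtain
\begin{equation}\label{eq:Phi}
\operatorname{supp}\Phi_+(\tau)\subset\overline{B_{R_*/2}},\qquad c\le\int\Phi_+(\tau)\le C,\qquad\Phi_+(0)=\phi .
\end{equation}
Moreover, $\Phi_+(\tau)\in H^{\alpha-\nu}$ for $\tau>0$. Since $S^*_\eps$ is positive, $\Phi_+(\tau+\eps)\le S^*_\eps\Phi_+(\tau)$.

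Step 2: The case $k=0$. Let $\zeta\in C_c^\infty(B_{R_*})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{3R_*/4}$. Put $U=\zeta u\ge0$ and
\[
Y(t)=\int U(t)\,\Phi_+(T-t)\ge0 .
\]
The function $Y$ is continuous on $[0,T]$ and locally Lipschitz on $[0,T)$. By Step 1, $Y(t-\eps)\le\int S_\eps U(t-\eps)\,\Phi_+(T-t)$. As $\eps\downarrow0$, the quotient $\eps^{-1}(U(t)-S_\eps U(t-\eps))$ tends to $(\partial_t-\cL^\flat)U(t)$ in $H^{\nu-\alpha}$. Hence, for a.e.\ $t$,
\[
Y'(t)\ge\big\langle(\partial_t-\cL^\flat)U(t),\Phi_+(T-t)\big\rangle .
\]
In $B_{2R_*/3}$, the equation and \eqref{eq:split} give
\[
(\partial_t-\cL^\flat)U=f+\cL\big((1-\zeta)u\big)+\cJ(\zeta u)-WU .
\]
There, the two middle terms add up to $\int u(t,y)H(x,y)\d y$ with $H(x,y)=(1-\zeta(y))K(x,y)+\zeta(y)J(x,y)$. If $\cL=\hL$, the arguments of $K$ and $J$ are interchanged. In both cases $H(x,y)\asymp w(y)$. With \eqref{eq:Phi} we arrive at
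\[
Y'\ge c\|u_+\|_w-C\|u_-\|_w-C\|f\|_\infty-\overline WY .
\]
We integrate this inequality and use $Y(0)\ge0$ and $Y(T)=\int u(T)\phi$. As $\phi$ was arbitrary, the claim follows.

Step 3: General $k$. Constants need not solve the dual equation, so we construct a substitute. Let $\varrho\ge4R_*$ with $\varrho^{-\alpha}\le A$, and let $\Psi=\int_0^1S_t\ind_{B_\varrho}\d t$. Then $\Psi\in H^\nu$, $0\le\Psi\le C$ and $\cL^\flat\Psi=S_1\ind_{B_\varrho}-\ind_{B_\varrho}$. By \eqref{eq:qflat} and Theorem~\ref{thm:ChKu}, $|S_t\ind_{B_\varrho}-1|\le CA$ on $B_{\varrho/2}$ for $t\le1$. Furthermore,
\[
|\cJ1-W|(x)\le2\int_{|x-y|>1}|K_a(x,y)|\d y\le CA .
\]
Using \eqref{eq:split}, we find a constant $C_*$ such that
\[
\|\Psi-1\|_{L^\infty(B_{R_*})}+\|\Psi-1\|_w+\|\cL\Psi\|_{L^\infty(B_{R_*})}\le C_*A .
\]
Let $C_*\delta_1\le\frac12$. Then $\tilde u=u-k\Psi+2C_*A|k|\Psi$ is nonnegative on $[0,T]\times B_{R_*}$. It differs from $u-k$ by at most $CA|k|$, both in $L^\infty(B_{R_*})$ and in $L^1_w$. It solves the equation in $B_{R_*}$ with a right-hand side bounded by $\|f\|_\infty+CA|k|$. We conclude by applying Step 2 to $\tilde u$.
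\end{proof}

\subsection{Proof of Theorem~\ref{thm:pos}}
The arguments for (i) and (iii) are of a type familiar from nondivergence equations, see \cite{CaSi09,Sil06}. Constants may now depend on $A$. We may assume $R=1$ and $(t_0,x_0)=0$. Convolution in $t$ maps solutions to solutions. After shrinking the cylinders slightly and passing to the limit, it therefore suffices to treat solutions that are smooth in time and are defined near $[-1,1]\times\overline{B_2}$.

\begin{proof}[Proof of (i)]
Step 1: Assume that $u$ is bounded on $Q(2)$, where $Q(\varrho)=(-\frac\varrho2,0]\times B_\varrho$. Let $M(\varrho)=\sup_{Q(\varrho)}|u|$. Given $1\le\varrho<\varrho'\le2$, put
\[
r=\min\big\{r_1,\ (\tfrac{\varrho'-\varrho}2)^{1/\alpha},\ \tfrac{\varrho'-\varrho}{R_*}\big\},
\]
where $r_1$ is a small constant. We apply Proposition~\ref{prop:WH} to $\pm u$ with $k=-M(\varrho')$, $T=r^\alpha$ and $(t_1,x_1)\in Q(\varrho)$. Note that $(\pm u-k)_+\ge M(\varrho')-|u|$, that $(\pm u-k)_-\le|u|$, and that $\tail(u;x_1,r)\le Cr^{-d}\|u\|_w$. For small $r_1$ the term $CAr^{\alpha-\beta}|k|$ is absorbed, and we get
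\[
M(\varrho)\le(1-c)M(\varrho')+Cr^{-d-\alpha}\int_{-1}^0\|u(t)\|_w\d t+C\|f\|_\infty .
\]
The standard iteration lemma \cite[Lemma 6.1]{Giu03} removes the first term on the right and gives (i).

Step 2: We remove the boundedness assumption. Let $\zeta$ be a smooth cutoff function, compactly supported in the domain of the equation and equal to $1$ near $\overline{Q(2)}$. Then $G=(\partial_t-\cL)(\zeta u)$ belongs to $C_c^\infty(\R;H^{\nu-\alpha})$. Near $\overline{Q(2)}$ it equals the bounded function $f+\cL((1-\zeta)u)$. Choose a second cutoff function $\zeta'$, equal to $1$ near $\overline{Q(2)}$, such that $\zeta'G$ is bounded. Let $G_n$ be the sum of $\zeta'G$ and a spatial mollification of $(1-\zeta')G$ at scale $1/n$. Then $G_n$ is bounded, $G_n=G$ near $\overline{Q(2)}$ for large $n$, and $G_n\to G$ in $C^1(\R;H^{\nu-\alpha})$. The functions
\[
U_n(t)=\int_0^\infty e^{\tau\cL}G_n(t-\tau)\d\tau
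\]
lie in $C^\infty(\R;H^\nu)$ and converge to $\zeta u$ in $C([-1,1];H^\nu)$. By the heat kernel bounds, each $U_n$ is bounded on $[-1,1]\times\R^d$. So Step 1 applies to the solutions $U_n+(1-\zeta)u$. Since $H^\nu$ embeds into $L^1_w$, the estimate passes to the limit.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix an integer $n\ge4$ such that $r=(2/n)^{1/\alpha}$ satisfies $R_*r\le1$ and $Ar^{\alpha-\beta}\le\delta_1$. Let $I_j=[\frac jn,\frac{j+1}n]$ and $m(t)=\|u(t)\|_w+\|f\|_\infty$. We use Proposition~\ref{prop:WH} with $k=0$ and $x_1\in B_1$. For $-n\le j\le n-2$ and $t\in I_{j+1}$ it gives
\[
\int_{I_j}m\le C\Big(\inf_{B_1}u(t)+\|f\|_\infty\Big)\le Cm(t).
\]
In particular, $\int_{I_j}m\le C\int_{I_{j+1}}m$. Hence $\int_{-1}^0m\le C(\inf_{B_1}u(t)+\|f\|_\infty)$ for all $t\in(\frac12,1)$. Together with (i), this is \eqref{eq:PHI}.
\end{proof}

\begin{proof}[Proof of (iii)]
It is enough to prove that the oscillation decays like a power on backward cylinders. We translate, rescale by a fixed factor and multiply $u$ by a constant. We may then assume that $u$ is a solution near $[-1,0]\times\overline{B_1}$, that $|u|\le\frac12$, and that $A$ and $\|f\|_\infty$ are at most $\delta_2$. Here $\delta_2\le\delta_1$ is chosen below, and the constants in the rest of the proof do not depend on it.

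Let $\theta=R_*^{-2}$ and $Q_j=(-\theta^{j\alpha},0]\times B_{\theta^j}$. We construct nested intervals $[m_j,M_j]$ of length $\theta^{j\gamma_0}$ that contain the values of $u$ on $Q_j$, starting with $[-\frac12,\frac12]$. Suppose they are known up to the index $j$. Let $r=\theta^j/R_*$ and $(t,x),(t',x')\in Q_{j+1}$. We apply Proposition~\ref{prop:WH} with $T=r^\alpha$ to $u\ge m_j$ at time $t$ and to $-u\ge-M_j$ at time $t'$. Both time intervals contain $(-r^\alpha,-r^\alpha/2)$, and $(u-m_j)_++(M_j-u)_+\ge\theta^{j\gamma_0}$. At these times and for $|y|<\theta^{j-i}$, $i\ge1$, the distance of $u$ from $[m_j,M_j]$ is at most $\theta^{j\gamma_0}(\theta^{-i\gamma_0}-1)$. If $\gamma_0\le\alpha-\beta$, the sum of the two inequalities gives
\[
\big(u(t,x)-m_j\big)+\big(M_j-u(t',x')\big)\ge\theta^{j\gamma_0}\Big(c-C\sum_{i\ge1}(\theta^{-i\gamma_0}-1)\theta^{(i-1)\alpha}-C\delta_2\Big).
\]
For small $\gamma_0$ and $\delta_2$, the bracket is at least $c/2\ge1-\theta^{\gamma_0}$. So the oscillation of $u$ on $Q_{j+1}$ is at most $\theta^{(j+1)\gamma_0}$, and the induction continues.
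\end{proof}

\section{Convex integration}\label{sec:CI}

In this section, constants depend only on $d$ and $\alpha$ unless stated otherwise. A \emph{polynomial} is a real trigonometric polynomial on $\T^d$, scalar or $\R^d$-valued. Its degree is the largest modulus $|\xi|$ of its frequencies. We write $e_\lambda(x)=\cos(\lambda x_1)$, and $L[k]$ denotes the operator with kernel $k$. The operator $\nabla\Delta^{-1}$ is a right inverse of the divergence on polynomials of mean zero. Writing it as a convolution, one sees that
\begin{equation}\label{eq:antidiv}
\|\nabla\Delta^{-1}F\|_\infty\le C\lambda^{-1}\|F\|_\infty\quad\text{if all frequencies of $F$ satisfy }\tfrac\lambda2\le|\xi|\le2\lambda .
\end{equation}

\subsection{The building block}
Fix a real radial function $\vartheta\in C_c^\infty(B_2)$ with $\vartheta=1$ on $B_1$. Let $\chi$ be the convolution kernel of the Fourier multiplier $\vartheta(D)$. It is a radial Schwartz function of integral one. Put
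\[
\psi_r(h)=r^{-d-\alpha}(\nabla\chi)(h/r),\qquad T_ru=\psi_r*u=r^{1-\alpha}\nabla\vartheta(rD)u .
\]
The vector field $\psi_r$ is odd, and $|\psi_r|$ is radial. Since $|h|^{d+\alpha}|\psi_r(h)|\le C\min\{|h|/r,r/|h|\}$, there is $C_\psi$ such that
\begin{equation}\label{eq:lacunary}
\sum_j|\psi_{r_j}(h)|\le C_\psi|h|^{-d-\alpha}\qquad\text{whenever }r_{j+1}\le r_j/2 .
\end{equation}
Let $C_0=2+8C_\psi$, and let $L_0$ be the operator with kernel $C_0|x-y|^{-d-\alpha}$. Its symbol is $-C_0\omega(\frac\alpha2)|\xi|^\alpha$. Let $Z_r$ be the operator with kernel $|\psi_r(x-y)|$. Its symbol is bounded in modulus by
\begin{equation}\label{eq:symbol}
Cr^{-\alpha}\min\{1,r^2|\xi|^2\}.
\end{equation}

\begin{lemma}\label{lem:block}
Let $r>0$, let $\lambda\in\N$ with $\lambda\ge8/r$, and let $a$ be an $\R^d$-valued polynomial with $\deg a\le1/r$. The kernel
\[
k_{r,\lambda,a}(x,y)=2\big(a(y)e_\lambda(y)-a(x)e_\lambda(x)\big)\cdot\psi_r(x-y)
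\]
is symmetric and satisfies $|k_{r,\lambda,a}(x,y)|\le4\|a\|_\infty|\psi_r(x-y)|$. Moreover,
\begin{itemize}
\item[(a)] $L[k_{r,\lambda,a}]u=-2e_\lambda\,a\cdot T_ru$ for every polynomial $u$ with $\deg u\le\lambda/4$;
\item[(b)] $L[k_{r,\lambda,a}]e_\lambda=r^{1-\alpha}\dv a$;
\item[(c)] $L[k_{r,\lambda,a}]e_\mu=0$ for $\mu\ge2\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
The kernel is symmetric because $\psi_r$ is odd, and the bound is clear. Let $b=2ae_\lambda$. The multiplier $\vartheta(rD)$ annihilates all frequencies $|\xi|\ge\lambda/4$, and in particular it annihilates $b$. Expanding the product $(u(y)-u(x))(b(y)-b(x))$ and using $\int\psi_r=0$, we find
\[
L[k_{r,\lambda,a}]u=r^{1-\alpha}\dv\vartheta(rD)(bu)-b\cdot T_ru .
\]
In cases (a) and (c), all frequencies of $bu$ satisfy $|\xi|\ge\lambda/2$, so the first term vanishes. In cases (b) and (c), $T_ru=0$. Finally, $be_\lambda=a+ae_{2\lambda}$, and $\vartheta(rD)$ maps this to $a$.
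\end{proof}

By (b), a fast oscillation of the solution can cancel a slowly varying error. By (a), the price is a new error of high frequency. By (c), the block does not act on later oscillations.

\subsection{The iteration}

\begin{proposition}\label{prop:iteration}
Let $\frac\alpha4\le\gamma<\frac\alpha2$. There are an integer $N$ with $N^\gamma\ge2$ and a number $\Lambda\le\exp(C/(\frac\alpha2-\gamma))$ with the following property. Let $u_0$ be a polynomial, $\eta>0$, and let $b_1,\dots,b_m$ be $\R^d$-valued polynomials with $\deg b_j\le2^j$ and $|b_j|\le\eta$. Put
\begin{equation}\label{eq:g}
g=L_0u_0+\sum_{j=1}^m2^{j(\alpha-1)}\dv b_j .
\end{equation}
Let $\lambda_1$ be any sufficiently large integer, and define for $n\ge1$
\[
\lambda_n=N^{n-1}\lambda_1,\qquad r_n=N^{-\alpha/2}\lambda_n^{-1},\qquad\eta_n=\tfrac\eta2N^{-\gamma(n-1)},\qqu\qquad u_n=u_0+\sum_{i=1}^n\eta_ie_{\lambda_i}.
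\]
Then there are symmetric kernels $K_1\le K_2\le\dots$ and polynomials $E_n$ such that
\begin{gather}
\label{eq:ell}
2|x-y|^{-d-\alpha}\le K_n(x,y)\le(\Lambda-1)|x-y|^{-d-\alpha},\\
\label{eq:induction}
L[K_n]u_n=g+E_ne_{\lambda_n},\qquad\deg E_n\le\tfrac12\lambda_n,\qquad\|E_n\|_\infty\le C_1\eta_nr_n^{-\alpha},
\end{gather}
where $C_1=C_1(d,\alpha)$.
\end{proposition}

\begin{proof}
Let $C_Z$ be the constant in \eqref{eq:symbol}, and let $C_1=C_0\omega(\frac\alpha2)+2C_Z+1$. We take the least integer $N$ with
\begin{equation}\label{eq:N}
N^{\alpha/4}\ge2,\qquad N^{1-\alpha/2}\ge8,\qquad N^{\alpha/2-\gamma}\ge4C_2,
\end{equation}
where $C_2=C_2(d,\alpha)\ge1$ is the constant in \eqref{eq:an} below. Then $\log N\le C/(\frac\alpha2-\gamma)$.

Step 1: We define
\[
K_1=C_0|x-y|^{-d-\alpha}+\sum_{j=1}^mk_{2^{-j},\lambda_1,b_j/\eta_1}.
\]
Since $|b_j/\eta_1|\le2$, \eqref{eq:lacunary} gives $2\le|x-y|^{d+\alpha}K_1\le2C_0$. For large $\lambda_1$, Lemma~\ref{lem:block}(a),(b) show that $L[K_1]u_1=g+E_1e_{\lambda_1}$ with
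\[
E_1=-C_0\omega(\tfrac\alpha2)\eta_1\lambda_1^\alpha-\frac2{\eta_1}\sum_{j=1}^mb_j\cdot T_{2^{-j}}u_0 .
\]
The sum does not depend on $\lambda_1$. So \eqref{eq:induction} holds for $n=1$ if $\lambda_1$ is large. We also take $\lambda_1$ so large that $\deg u_0\le\lambda_1$ and that the Fourier coefficients of $u_0$ satisfy $\sum_\xi|\xi||\hat u_0(\xi)|\le\eta_1\lambda_1$. As $N^{1-\gamma}\ge2$, we then have
\begin{equation}\label{eq:Wiener}
\|\nabla u_n\|_\infty\le\sum_\xi|\xi||\hat u_n(\xi)|\le3\eta_n\lambda_n\qquad\text{for all }n\ge1 .
\end{equation}

Step 2: Assume \eqref{eq:induction} for some $n$. The polynomial $E_ne_{\lambda_n}+N^\alpha Z_{r_n}u_n$ has mean zero. We set
\begin{align*}
a_n&=-\frac{r_n^{\alpha-1}}{\eta_{n+1}}\nabla\Delta^{-1}\big(E_ne_{\lambda_n}+N^\alpha Z_{r_n}u_n\big),\\
K_{n+1}&=K_n+N^\alpha|\psi_{r_n}(x-y)|+k_{r_n,\lambda_{n+1},a_n}.
\end{align*}
By \eqref{eq:N}, $\deg a_n\le\frac32\lambda_n\le1/r_n$ and $\lambda_{n+1}\ge8/r_n$. Thus Lemma~\ref{lem:block} applies to the new block. From \eqref{eq:antidiv}, \eqref{eq:symbol} and \eqref{eq:Wiener} we obtain
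\begin{align*}
\|\nabla\Delta^{-1}(E_ne_{\lambda_n})\|_\infty&\le C\lambda_n^{-1}\eta_nr_n^{-\alpha}=CN^{\alpha/2}\eta_nr_n^{1-\alpha},\\
N^\alpha\|\nabla\Delta^{-1}Z_{r_n}u_n\|_\infty&\le CN^\alpha r_n^{2-\alpha}\eta_n\lambda_n=CN^{\alpha/2}\eta_nr_n^{1-\alpha}.
\end{align*}
The jump length $r_n$ was chosen to balance these two terms. Since $\eta_n=N^\gamma\eta_{n+1}$,
\begin{equation}\label{eq:an}
\|a_n\|_\infty\le C_2N^{\alpha/2+\gamma}\le\tfrac14N^\alpha .
\end{equation}
The last inequality is where $\gamma<\alpha/2$ is needed. It implies $0\le K_{n+1}-K_n\le2N^\alpha|\psi_{r_n}(x-y)|$. By \eqref{eq:lacunary}, the bounds \eqref{eq:ell} hold for $K_{n+1}$ with $\Lambda=1+2C_0+2C_\psi N^\alpha$.

Step 3: We compute the new error. By Lemma~\ref{lem:block}(c), all blocks contained in $K_n$ annihilate $e_{\lambda_{n+1}}$. Define $\mu_n$ by $(L_0+N^\alpha\sum_{i\le n}Z_{r_i})e_{\lambda_{n+1}}=-\mu_ne_{\lambda_{n+1}}$. By \eqref{eq:symbol},
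\[
0\le\mu_n\le C_0\omega(\tfrac\alpha2)\lambda_{n+1}^\alpha+2C_ZN^\alpha r_n^{-\alpha}\le(C_1-1)r_{n+1}^{-\alpha}.
\]
We have $T_{r_n}u_n=r_n^{1-\alpha}\nabla u_n$. So Lemma~\ref{lem:block}(a),(b) give
\begin{align*}
L[K_{n+1}]u_n&=g+E_ne_{\lambda_n}+N^\alpha Z_{r_n}u_n-2r_n^{1-\alpha}(a_n\cdot\nabla u_n)e_{\lambda_{n+1}},\\
L[K_{n+1}](\eta_{n+1}e_{\lambda_{n+1}})&=\eta_{n+1}r_n^{1-\alpha}\dv a_n-\eta_{n+1}\mu_ne_{\lambda_{n+1}}.
\end{align*}
We add the two lines. By the choice of $a_n$, the sum equals $g+E_{n+1}e_{\lambda_{n+1}}$ with
\[
E_{n+1}=-\eta_{n+1}\mu_n-2r_n^{1-\alpha}a_n\cdot\nabla u_n .
\]
Its degree is at most $\frac52\lambda_n\le\frac12\lambda_{n+1}$. Finally, by \eqref{eq:Wiener}, \eqref{eq:an} and \eqref{eq:N},
\[
2r_n^{1-\alpha}\|a_n\cdot\nabla u_n\|_\infty\le\tfrac32N^\alpha r_n^{1-\alpha}\eta_n\lambda_n=\tfrac32N^{\gamma-\alpha/2}\eta_{n+1}r_{n+1}^{-\alpha}\le\eta_{n+1}r_{n+1}^{-\alpha}.
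\]
This proves \eqref{eq:induction} for $n+1$.
\end{proof}

The functions $u_n-u_0$ are the partial sums of a Weierstrass series. Thus $(u_n)$ is bounded in $C^\gamma(\R^d)$ and converges uniformly to a function $u_\infty$. We have $|u_n-u_0|\le\eta$ for all $n\le\infty$.

\begin{remark}\label{rem:anyg}
If $\alpha\ge1$, then every polynomial $g$ of mean zero has the form \eqref{eq:g}, whatever $u_0$ and $\eta$ are. Indeed, let $m=2l$ with $l$ large, let $b_j=0$ for $j\le l$, and let
\[
b_j=l^{-1}2^{j(1-\alpha)}\nabla\Delta^{-1}(g-L_0u_0)\qquad\text{for }l<j\le2l .
\]
\end{remark}

\subsection{The antisymmetric part}
After $n$ steps, the error has frequency $\lambda_n$ and size $O(\lambda_n^{\alpha-\gamma})$. An antisymmetric kernel of order $\alpha-\gamma$ removes it.

\begin{lemma}\label{lem:anti}
In the situation of Proposition~\ref{prop:iteration}, let $\alpha-\gamma<\beta<\alpha$ and $\eps>0$. Let $k\in\R$ be such that $\min(u_\infty+k)>0$. Then for all large $n$ there is $K\in\cK(\Lambda,\beta,\eps)$ with $K_s=K_n$ and bounded $K_a$ such that $\hL(u_n+k)=g$.
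\end{lemma}

\begin{proof}
Let $u=u_n+k$. For large $n$ it is bounded below by a positive number independent of $n$. Put $F=E_ne_{\lambda_n}$, $\chi_n(h)=(\lambda_n/4)^d\chi(\lambda_nh/4)$ and
\[
K_a(x,y)=\frac{F(x)-F(y)}{u(x)+u(y)}\,\chi_n(x-y),\qquad K=K_n+K_a .
\]
All frequencies of $F$ satisfy $|\xi|\ge\lambda_n/2$, so $\chi_n*F=0$. Therefore
\[
\hL u(x)=L[K_n]u(x)-\int\big(u(x)+u(y)\big)K_a(x,y)\d y=g(x)+F(x)-F(x)=g(x).
\]
For $\tau\in\{\alpha,\beta\}$ we have $|\chi_n(h)|\le C\lambda_n^{-\tau}|h|^{-d-\tau}$. By \eqref{eq:induction},
\[
|K_a(x,y)|\le C'\lambda_n^{\alpha-\gamma-\tau}|x-y|^{-d-\tau}
\]
with $C'$ independent of $n$. In both cases the exponent of $\lambda_n$ is negative. In view of \eqref{eq:ell}, this gives $K\in\cK(\Lambda,\beta,\eps)$ for large $n$.
\end{proof}

\begin{remark}\label{rem:structure}
Two properties of these kernels can be read off from the construction. First, $K-C_0|x-y|^{-d-\alpha}$ is bounded in modulus by a multiple of $w(x-y)$. Hence $L-L_0$ and $\hL-L_0$ are bounded on $L^2$ and on $L^\infty$, with norms that depend on $n$. Second, suppose that $u_0$ and the $b_j$ depend only on $x_1$ and that the $b_j$ point in the $x_1$-direction. Then the same is true for all $a_n$, and $K(x,x+h)$ is invariant under $(h_1,h')\mapsto(h_1,-h')$.
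\end{remark}

\section{Proofs of the sharpness results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Let $\gamma=\frac\alpha2-\frac12(\beta-\frac\alpha2)$. Then $\frac\alpha4<\gamma<\frac\alpha2$ and $\alpha-\gamma<\beta$. We take $\Lambda$ from Proposition~\ref{prop:iteration} and apply Lemma~\ref{lem:anti} to four sets of data.

(i) Let $u_0=0$, $b_j=0$ and $\eta=1$, so that $g=0$. The function $u_\infty$ has mean zero, and
\[
-\min u_\infty=\fint_{\T^d}(u_\infty-\min u_\infty)\ge\fint_{\T^d}(u_\infty-\min u_\infty)e_{\lambda_1}=\frac{\eta_1}2=\frac14 .
\]
Take $k=\frac\eps2-\min u_\infty$. For large $n$, the solution $u=u_n+k$ satisfies $0<u\le3$ and $\min u\le\eps$, and its mean is at least $\frac14$. It depends only on $x_1$ and has period $2\pi/\lambda_1$. The claim follows if $\lambda_1$ is large in terms of $\eps$.

(ii) We use the normalized Fej\'er kernels $F_j(x)=|2^{-j}\sum_{l=0}^{2^j-1}e^{ilx_1}|^2$. They satisfy $0\le F_j\le F_j(0)=1$ and $\deg F_j<2^j$, and their Fourier coefficients lie in $[0,2^{-j}]$. In particular, $\|F_j\|_{L^2(\T^d)}\le C2^{-j/2}$. Let
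\[
u_0=\sum_{j=1}^mF_j,\qquad b_j=-2^{j(1-\alpha)}\nabla\Delta^{-1}L_0F_j .
\]
Then $g=0$, and $|b_j|\le C2^{-j\alpha}\sum_{0<l<2^j}l^{\alpha-1}\le\eta$ for some $\eta=\eta(d,\alpha)$. With $k=\eta+1$ we get a positive solution with $u(0)\ge m$ and $\|u\|_{L^2(\T^d)}\le C(d,\alpha)$. It remains to take $m$ large.

(iii) Choose a polynomial $u_0$ with $|u_0-\phi-\frac\eps2|\le\frac\eps8$. Let $\eta=\frac\eps8$, $k=0$ and $g=0$, which is possible by Remark~\ref{rem:anyg}.

(iv) Let $M$ be large. We use Remark~\ref{rem:anyg} with $u_0=2$, $\eta=1$, $k=0$ and $g=-M\cos x_1$. This gives a kernel $K$ and a polynomial $\Theta$ with
\[
1\le\Theta\le3,\qquad\hL\Theta\le-M/2\quad\text{in }B_1 .
\]
For $v\in C_c^\infty(B_1)$ we have $L(v^2)-2vLv=\int(v(y)-v(\cdot))^2K(\cdot,y)\d y$. Integration against $\Theta$ yields
\begin{equation}\label{eq:Hardy}
\cE(v,\Theta v)\ge\frac12[v]^2_{\alpha/2}-\frac12\int v^2\,\hL\Theta\ge\frac12[v]^2_{\alpha/2}+\frac M4\|v\|_{L^2}^2 .
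\end{equation}
By Remark~\ref{rem:structure}, the form $(v,\varphi)\mapsto\cE(v,\Theta\varphi)$ is bounded on the closure $X$ of $C_c^\infty(B_1)$ in $H^{\alpha/2}$. By \eqref{eq:Hardy} it is coercive there. Hence the elliptic and the parabolic Dirichlet problem for $L$ in $B_1$ are solvable in $X$. The weak maximum principle follows in the usual way, by testing with truncations multiplied by $\Theta$ and using $K\ge0$.

Let $u$ solve $\partial_tu=Lu$ in $(0,\infty)\times B_1$ with $u(t)\in X$ and $u(0)=\ind_{B_1}$. Then $0\le u\le1$. Testing with $\Theta u$ gives
\[
\frac M4\int_0^\infty\|u(t)\|_{L^2}^2\d t\le\frac12\int_{B_1}\Theta\le\frac32|B_1| .
\]
We extend $u$ by $1$ to $(-\infty,0)\times\R^d$. Since $L1=0$ and $t\mapsto u(t)$ is continuous in $L^2(B_1)$, the extension is a solution of finite energy in $\R\times B_1$.

Finally, let $\phi$ be independent of $x_1$. By the symmetry in Remark~\ref{rem:structure},
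\[
L\phi(x)=\frac12\int\big(\phi(x+h)+\phi(x-h)-2\phi(x)\big)K(x,x+h)\d h,
\]
so $|L\phi|\le C\Lambda\|\phi\|_{C^2}$. Let $v\in X$ solve $-Lv=L\phi$ in $B_1$. Then $u=\phi+v$ is a nonnegative solution to $Lu=0$ in $B_1$. By \eqref{eq:Hardy}, $\|v\|_{L^2}\le12M^{-1}\|L\phi\|_{L^2(B_1)}$. Since $\Lambda$ does not depend on $M$, both claims follow for large $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
If $\beta\le\alpha/2$, then $\beta<\sigma$ for every admissible $\sigma$, and Theorem~\ref{thm:pos} applies. Let $\beta>\alpha/2$. Then Theorem~\ref{thm:neg}(i) rules out (a) and (b), and Theorem~\ref{thm:neg}(iv) rules out (d). For (c), let $K$ and $u$ be as in Theorem~\ref{thm:neg}(ii). By Remark~\ref{rem:structure}, the perturbation series for $e^{t\hL}$ around $e^{tL_0}$ converges on $L^2$ and on $L^\infty$. So the bounded stationary solution $u$ satisfies $u=\int q_1(y,\cdot)u(y)\d y$. The upper bound in \eqref{eq:HK} would give $\sup u\le C\sup(w*u)\le C\|u\|_{L^2(\T^d)}$. This is false for small $\eps$.
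\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Both claims become stronger as $\gamma$ increases, so we may assume $\gamma\ge\alpha/4$. We apply Proposition~\ref{prop:iteration} with $g=0$ and let $K=\lim K_n$. This kernel is symmetric, satisfies \eqref{Kell}, and is invariant under joint translations of $x$ and $y$ by periods.

(i) Let $\varphi\in C_c^\infty(\R^d)$. By \eqref{eq:induction} and \eqref{eq:antidiv},
\[
|\cE^{K_n}(u_n,\varphi)|\le\|\nabla\Delta^{-1}(E_ne_{\lambda_n})\|_\infty\|\nabla\varphi\|_{L^1}=O(\lambda_n^{\alpha-1-\gamma}),
\]
which tends to zero. The sequence $(u_n)$ is bounded in $C^\gamma$, and $1+\gamma>\alpha$. So dominated convergence gives $\cE(u_\infty,\varphi)=0$. The function $u_\infty$ is not constant, and $|u_\infty-u_0|\le\eta$. For every $\alpha$ we can take $u_0=0$ and $b_j=0$. For $\alpha\ge1$, both $u_0$ and $\eta$ are arbitrary by Remark~\ref{rem:anyg}.

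(ii) Take $u_0=0$ and $b_j=0$. Let $\cE_\T$ be the form $\cE$ with the integration in $x$ restricted to one period. As in (i), $\cE_\T(\varphi,u_\infty)=0$ for all $\varphi\in C^\infty(\T^d)$. By the Lax--Milgram theorem there is $v\in H^{\alpha/2}(\T^d)$ with $\cE_\T(v,\varphi)=\int_{\T^d}e_{\lambda_1}\varphi$ for all such $\varphi$. That is, $-Lv=e_{\lambda_1}$.

Suppose that $v\in W^{\alpha-\gamma,1}(\T^d)$. Since $u_\infty\in C^\gamma$, the functional $\cE_\T(\cdot,u_\infty)$ is continuous on this space. Smooth functions are dense in it, so $\cE_\T(v,u_\infty)=0$. On the other hand, dominated convergence gives
\[
\cE_\T(v,u_\infty)=\lim_{n\to\infty}\cE_\T(v,u_n)=\eta_1\int_{\T^d}e_{\lambda_1}^2>0,
\]
a contradiction.
\end{proof}

\end{document}
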